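\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{natbib}
\usepackage[a4paper, total={6in, 9in}]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\St}{\widetilde S}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{procedure}[theorem]{Procedure}

\title{Sharp Tube Bounds for Complex Algebraic Models of Any Degree and Codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Many models for complex-valued data are defined by polynomial equations.
The distance from an observation to such a model determines the likelihood ratio statistic, and its reciprocal often serves as a condition number.
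Existing upper bounds on the probability that this distance is small grow linearly with the degree of the model, and they exceed one at moderate distances.
To our knowledge, the largest value this probability can take for a given degree and codimension has not been determined.
Here, we determine it.
For every complex variety of codimension $m$ and degree $d$, and every Gaussian mean, the likelihood ratio statistic is stochastically at least as large as the minimum of $d$ independent chi-squared variables on $2m$ degrees of freedom.
No smoothness is assumed, and the bound does not involve the ambient dimension $n$.
It is attained at all distances simultaneously whenever $n\ge dm$.
In the same range we solve the corresponding extremal problem in complex projective space.
The proof splits the variety into its $d$ algebraic branches and deforms them until they are independent.
We apply the bound to rank deficient matrices and to sums of exponentials.

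\medskip\noindent
\emph{Keywords:} Algebraic models; Condition numbers; \v{S}id\'ak inequality; Volume of tubes
\end{abstract}

\section{Introduction}

Measurements in magnetic resonance, radar, and array processing are complex-valued, and their noise is commonly modeled as circular Gaussian.
The signal is often assumed to satisfy polynomial constraints, as when it is a matrix of low rank or a sum of a few exponentials.
The signals that satisfy the constraints form an algebraic variety, and least squares finds the point of the variety nearest to the data.
The residual distance is used to test the model \citep{drton2009} and to estimate the noise level.
The same distance appears in numerical analysis, where the variety is the set of ill-posed inputs and a small distance means a large condition number \citep{demmel1988}.

In both settings one needs the probability that a random point lies in a tube about the variety.
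Exact formulas are available for smooth varieties and thin tubes \citep{weyl1939,gray2004}.
Most models of interest are singular, so a long line of work has instead bounded the probability using only the degree $d$ and codimension $m$ \citep{renegar1987,demmel1988,burgisser2006,beltran2007}.
These bounds are proportional to $d$.
Like the Bonferroni correction for $d$ tests, they ignore overlap, and they give no information once the tube is moderately thick.

The opposite extremal problem is better understood.
Among zero sets of $m$ holomorphic functions that pass through the mean, a linear subspace has the tube of smallest Gaussian probability \citep{klartag2018}, in analogy with the waist theorem of \citet{gromov2003}.
To our knowledge, it has remained unknown which varieties of a given degree and codimension have the largest tubes.

We show that a union of $d$ subspaces with mutually orthogonal normal spaces is extremal at every radius.
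Thus the Bonferroni form of the existing bounds can be replaced by the product form of \citet{sidak1967}, with the degree as the number of tests.
This is not a statement about $d$ separate events.
An irreducible variety cannot be divided globally into $d$ sheets, and the sheets that exist locally are curved.
The main step of the proof is an algebraic substitute for such a division.

In Section \ref{sec:overview} we fix notation and review what is known about tubes.
In Section \ref{sec:bound} we present the new bounds and the counting theorem behind them.
In Section \ref{sec:examples} we evaluate the bounds for two common models.
All proofs are given in the Supplement.

\section{Overview of Tube Bounds}
\label{sec:overview}

Throughout, $Z$ is a standard complex Gaussian vector in $\C^n$, with density $\pi^{-n}e^{-|z|^2}$, and we observe
\begin{equation}\label{eq:model}
Y=\theta+\sigma Z,\qquad \theta\in\C^n,\quad \sigma>0 .
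\end{equation}
A variety $V\subset\C^n$ is a nonempty common zero set of polynomials, and it may be singular or reducible.
We say that $V$ has codimension $m\ge1$ if all of its irreducible components have dimension $n-m$.
Its degree $d$ is the number of points in which it meets a generic affine subspace of dimension $m$.
We call $V$ a cone if it is invariant under scalar multiplication.

The statistic of interest is
\[
D_V=\sigma^{-2}\dist(Y,V)^2 ,
\]
so that $2D_V$ is the likelihood ratio statistic for $H_0:\theta\in V$.
If $V$ is an affine subspace containing $\theta$, then $2D_V\sim\chi^2_{2m}$ and $\P(D_V>t)$ equals
\[
Q_m(t)=e^{-t}\sum_{j=0}^{m-1}\frac{t^j}{j!}.
\]

\begin{definition}[Orthogonal arrangement]
Let $dm\le n$, and write $z^{(1)},\ldots,z^{(d)}$ for $d$ disjoint blocks of $m$ coordinates of $z\in\C^n$.
The \emph{orthogonal arrangement} is
\[
L_{d,m}=\bigcup_{j=1}^d\{z: z^{(j)}=0\}.
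\]
\end{definition}

This is a cone of codimension $m$ and degree $d$.
Because $\dist(Z,L_{d,m})^2=\min_j|Z^{(j)}|^2$, its tail probability at $\theta=0$ is $Q_m(t)^d$.
Table \ref{tab:known} summarizes the results discussed below.

\begin{table}[h]
\centering
\small
\begin{tabular}{l|lll}
Result & Varieties & Radii & Conclusion\\
\hline
Tube formulas & Smooth & Small & Exact value\\
Degree bounds & All & All & Upper bound, linear in $d$\\
Waist inequality & Zero sets of $m$ functions & All & Sharp lower bound\\
Plank theorems & Hypersurfaces & Up to $d^{-1/2}$ & One point outside the tube\\
\hline
Theorems \ref{thm:gauss} and \ref{thm:sphere} & All & All & Upper bound, sharp if $dm\le n$
\end{tabular}
\caption{A summary of results on tubes about complex varieties.}
\label{tab:known}
\end{table}

\subsection{Bounds that are linear in the degree}

The bounds of \citet{renegar1987}, \citet{demmel1988}, and \citet{beltran2007} have the form of a constant times $d\,r^{2m}$ for a tube of small radius $r$.
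\citet{burgisser2006} allow a random perturbation of an arbitrary input.
Volume comparison for submanifolds \citep{heintze1978} also gives bounds proportional to the volume of the variety, and hence to its degree.
Related estimates hold for real varieties \citep{lotz2015} and for Pfaffian sets \citep{lezeau2026}.

In our setting, the best possible bound that is a multiple of $d\{1-Q_m(t)\}$ is
\begin{equation}\label{eq:linear}
\P(D_V\le t)\le d\{1-Q_m(t)\},
\end{equation}
since the orthogonal arrangement attains it to first order as $t\to0$.
We use \eqref{eq:linear} as the benchmark.
Its right side exceeds one as soon as $1-Q_m(t)>1/d$.

\subsection{Lower bounds and plank theorems}

\citet{klartag2018} proved that $\P(D_V>t)\le Q_m(t)$ when $\theta\in V$ and $V$ is the zero set of $m$ holomorphic functions.
The complex plank theorem of \citet{ball2001} goes in the direction we need, but it produces a point rather than a probability.
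\citet{ortega2022} reproved it by maximizing the modulus of a product of linear forms.
\citet{glazyrin2023} extended that argument to show that some unit vector is at distance at least $d^{-1/2}$ from any given hypersurface cone of degree $d$.

\section{The Product Bound}
\label{sec:bound}

\subsection{Gaussian observations}

Our main result treats several varieties at once, each with its own radius.
It therefore also covers algebraic sets whose components have different dimensions.

\begin{theorem}\label{thm:gauss}
Assume model \eqref{eq:model}.
For $i=1,\ldots,p$, let $V_i\subset\C^n$ be a variety of codimension $m_i$ and degree $d_i$, and let $t_i\ge0$.
Then
\begin{equation}\label{eq:main}
\P\left(D_{V_i}>t_i\text{ for all }i\right)\ \ge\ \prod_{i=1}^p Q_{m_i}(t_i)^{d_i}.
\end{equation}
Equality holds for all $t_1,\ldots,t_p$ when $\theta=0$ and the $V_i$ are orthogonal arrangements on disjoint sets of coordinates.
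\end{theorem}

For a single variety and $n\ge dm$, this gives the exact solution of the extremal problem,
\[
\max_{V,\,\theta}\ \P(D_V\le t)=1-Q_m(t)^d ,
\]
where $V$ ranges over varieties of codimension $m$ and degree $d$.
The value is less than one for every $t$, and it is strictly smaller than the benchmark \eqref{eq:linear} for every $t>0$ and $d\ge2$.

Combined with Klartag's theorem, it also describes how far the likelihood ratio test can be from similar.
Suppose that $V$ has codimension $m$ and is defined by $m$ equations, and that we reject when $2D_V$ exceeds the upper $\alpha$ quantile of $\chi^2_{2m}$.
Then the rejection probability lies between $\alpha^d$ and $\alpha$ at every $\theta\in V$, including the singular points.

The following consequence is convenient when the degree is large.

\begin{corollary}\label{cor:weibull}
For every variety of codimension $m$ and degree $d$, and every $\theta$,
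\[
\P(D_V>t)\ge\exp\left(-\frac{d\,t^m}{m!}\right),
\qquad
\E D_V\ge\Gamma\left(1+\frac1m\right)\left(\frac{m!}{d}\right)^{1/m}.
\]
\end{corollary}

\subsection{Observations on the sphere}

The classical form of the problem concerns a cone $V$ and a vector $U$ that is uniform on the unit sphere of $\C^n$.
Here $\dist(U,V)$ is the sine of the Fubini--Study distance to the projective variety, and $1/\dist(U,V)$ is a conic condition number in the sense of \citet{burgisser2006}.

\begin{theorem}\label{thm:sphere}
Let $V\subset\C^n$ be a cone of codimension $m<n$ and degree $d$, with $dm\le n$.
Then, for all $s\ge0$,
\[
\P\{\dist(U,V)^2>s\}\ \ge\ \P\Big(\min_{j\le d}|U^{(j)}|^2>s\Big).
\]
That is, among projective varieties of this degree and codimension, the orthogonal arrangement has the tube of largest Fubini--Study volume at every radius.
\end{theorem}

\subsection{Counting polynomials that vanish on the model}

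Both theorems follow from a count of polynomials.
Let $S=\C[z_1,\ldots,z_n]$, and let $I_T(V)$ be the ideal of polynomials whose partial derivatives of order less than $T$ all vanish on $V$.
When $T$ is large, a polynomial in $I_T(V)$ has almost no weighted $L^2$ mass near $V$.
If there are many such polynomials, then the complement of the tube must be large enough to hold them.

This link between dimension and volume is the basis of the theory of partial Bergman kernels \citep{shiffman2004,berman2009,ross2017}.
We use only an elementary form of it, which we prove in the Supplement.
The new ingredient is a lower bound on the dimension that depends on $V$ only through $d$ and $m$, up to terms that vanish in the limit.

For a graded vector space $J=\bigoplus_kJ_k$, write $H_J(\xi)=\sum_k\xi^k\dim J_k$ for $0<\xi<1$.
Define the negative binomial tail
\[
q_{m,T}(\xi)=(1-\xi)^m\sum_{l\ge T}\binom{l+m-1}{m-1}\xi^l .
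\]
When $dm\le n$, let $M(k,T)$ be the number of monomials of degree $k$ in $S$ that have degree at least $T$ in each of the blocks $z^{(1)},\ldots,z^{(d)}$.
Thus $M(k,T)=\dim I_T(L_{d,m})_k$.

\begin{theorem}\label{thm:count}
Let $V\subset\C^n$ be a cone of codimension $m$ and degree $d$.
Then the following hold:
\begin{enumerate}
\item There is a positive function $\kappa$, depending only on $V$, with $\kappa(\xi)\to1$ as $\xi\uparrow1$, such that for every homogeneous ideal $J\subset S$, every $T\ge1$, and every $0<\xi<1$,
\[
H_{J\cap I_T(V)}(\xi)\ \ge\ \kappa(\xi)\,q_{m,T}(\xi)^d\,H_J(\xi).
\]
\item If $dm\le n$, there is an integer $c\ge0$, depending only on $V$, such that for all $k\ge0$ and $T\ge1$,
\[
\dim I_T(V)_{k+c}\ \ge\ M(k,T).
\]
\end{enumerate}
\end{theorem}

The proof has three steps.
First, we choose coordinates $z=(x,y)$, with $x\in\C^m$, so that $V$ is the graph of a $d$-valued algebraic function of $y$.
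After its values $s_1,\ldots,s_d$ are adjoined to the coefficient ring, each branch is defined by equations $x=s_j$ that are linear in $x$.
Second, we move the $j$th branch to $x=s_j+\varepsilon w_j$.
For suitable $w_j$, the moved branches are coordinate subspaces, and the count is explicit.
Returning to $\varepsilon=0$ can only increase the count, by the semicontinuity of rank that is standard in polynomial interpolation.
Third, we return to ordinary polynomials by taking traces, at the cost of a bounded change in degree.

\subsection{A confidence limit for the noise level}

Because Theorem \ref{thm:gauss} holds for every $\theta$, it gives an upper confidence limit for $\sigma^2$ that is valid even if the fitted model is wrong.

\begin{procedure}[Degree-adjusted confidence limit]
Assuming model \eqref{eq:model}, and given a variety $V$ of codimension $m$ and degree $d$:
\begin{enumerate}
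\item Compute the residual sum of squares $\mathrm{RSS}=\dist(Y,V)^2$.
\item Find $t_\alpha$ such that $Q_m(t_\alpha)=(1-\alpha)^{1/d}$.
\item Report the limit $\sigma^2\le\mathrm{RSS}/t_\alpha$.
\end{enumerate}
\end{procedure}

The coverage is $\P(D_V\ge t_\alpha)\ge1-\alpha$.
It equals $1-\alpha$ for the orthogonal arrangement at $\theta=0$, so no larger constant depending only on $d$, $m$, and $\alpha$ can replace $t_\alpha$.

\section{Examples}
\label{sec:examples}

\subsection{Rank deficient matrices}

Let $a\le b$, and let $V$ be the set of $a\times b$ matrices of rank less than $a$.
It has codimension $b-a+1$ and degree $\binom{b}{a-1}$ \citep{harris1992}.
The distance to $V$ is the smallest singular value $s_{\min}$.
Hence, for every fixed matrix $\Theta$,
\begin{equation}\label{eq:matrix}
\P\{s_{\min}(\Theta+Z)^2>t\}\ \ge\ Q_{b-a+1}(t)^{\binom{b}{a-1}} .
\end{equation}
For square matrices the right side is $e^{-at}$, which is the exact value at $\Theta=0$ \citep{edelman1988}.
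Table \ref{tab:matrix} compares \eqref{eq:matrix} with the benchmark for $4\times5$ matrices.
The two agree for thin tubes, and only the product bound remains informative for thick ones.

\begin{table}[h]
\centering
\begin{tabular}{l|rrrr}
$t$ & 0.10 & 0.25 & 0.50 & 1.00\\
\hline
Linear bound \eqref{eq:linear} & 0.953 & 0.735 & 0.098 & 0\\
Product bound \eqref{eq:main} & 0.954 & 0.764 & 0.389 & 0.046
\end{tabular}
\caption{Lower bounds on $\P(D_V>t)$ for $m=2$ and $d=10$, obtained by evaluating the two formulas. A negative bound is reported as zero.}
\label{tab:matrix}
\end{table}

\subsection{Sums of exponentials}

Let $V\subset\C^n$ be the closure of the set of signals $\theta_j=\sum_{l=1}^r c_l\lambda_l^{\,j}$, $j=0,\ldots,n-1$, where $2r<n$.
This is the cone over a secant variety of the rational normal curve.
It has codimension $n-2r$ and degree $\binom{n-r}{r}$ \citep{eisenbud1988}.
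Whatever the true signal, the least squares fit of $r$ exponentials therefore satisfies
\[
\P(\mathrm{RSS}>\sigma^2t)\ \ge\ Q_{n-2r}(t)^{\binom{n-r}{r}} .
\]
The fit removes $2r$ complex degrees of freedom, as a linear model would.
The entire cost of searching over the nonlinear parameters is bounded by the exponent.

\section{Discussion}

We determined the largest Gaussian probability of a tube about a complex variety of given degree and codimension.
For the lower tail of the residual distance, a model of degree $d$ is no more flexible than a choice among $d$ independent linear models of the same dimension.

The complex structure is necessary.
In the real case the product bound fails already for unions of hyperplanes \citep{sidak1971}, although the corresponding inequality for product moments holds \citep{ouimet2026}.
For example, take three lines through the origin of $\mathbb R^2$ at equal angles, and let $\tau$ be the standard Gaussian probability of one strip of half-width $r$.
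The union of the three strips has probability $3\tau-6\sqrt3\,r^2/(2\pi)+O(r^3)$.
For small $r$ this exceeds the value $3\tau-12r^2/(2\pi)+O(r^3)$ for three independent strips.

Two refinements are not addressed by our results.
When $dm>n$, Theorem \ref{thm:gauss} remains valid, but the orthogonal arrangement does not fit in $\C^n$, and we do not identify the maximum or extend Theorem \ref{thm:sphere}.
Also, our extremal variety is reducible, and a smaller bound may hold for irreducible varieties of codimension at least two.

\pagebreak
\begin{center}
\textbf{\large Supplementary material}
\end{center}
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}

\section{Supplementary proofs}

We use the following standard facts \citep{eisenbud1995,harris1992}, along with elementary Galois theory.
All graded algebras below are finitely generated over $\C$ by elements of degree one.

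\begin{enumerate}
\item[(F1)] Let $V$ be a cone of codimension $m$ and degree $d$, with vanishing ideal $I(V)$.
There are linear coordinates $z=(x,y)\in\C^m\times\C^{n-m}$ in which $R=S/I(V)$ is a finite module over $A=\C[y]$.
Its rank is $d$, and the only point of $V$ with $y=0$ is the origin.
\item[(F2)] Minimal primes over a homogeneous ideal are homogeneous.
\item[(F3)] If a graded domain has dimension $n$, and $n$ elements of degree one have the origin as their only common zero on its variety, then these elements are algebraically independent and the domain is a finite module over the polynomial ring they generate.
\item[(F4)] If $N$ is a finite graded module over a polynomial ring in $n$ variables of degree one, then $(1-\xi)^nH_N(\xi)$ tends to the rank of $N$ as $\xi\uparrow1$.
\end{enumerate}

\subsection{Splitting the model into branches}

In this subsection and the next, $V$ is a cone of codimension $m$ and degree $d$, with coordinates as in (F1).
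Note that $S=A[x]$.

\begin{lemma}\label{lem:branch}
There are a graded domain $B\supset A$, finite over $A$ of some rank $G$, vectors $s_1,\ldots,s_d\in(B_1)^m$ whose entries generate $B$ over $A$, and a finite group $\mathcal G$ of graded $A$-automorphisms of $B$ that permutes the $s_j$, with the following properties:
\begin{enumerate}
\item The map $\Tr=\sum_{g\in\mathcal G}g$ takes $B$ into $A$.
There are homogeneous $b_1,\ldots,b_G\in B$, linearly independent over $A$, such that $\Tr(b_ib)=0$ for all $i$ implies $b=0$.
\item A polynomial $f\in S$ lies in $I(V)$ if and only if $f(s_j,y)=0$ for all $j$.
\item If $f\in S$ and $\partial_x^\alpha f(s_j,y)=0$ for all $j$ and all $|\alpha|<T$, then $f\in I_T(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the fraction field of $A$, with algebraic closure $\bar F$.
Every component of $V$ has dimension $n-m$ and is finite over $\C^{n-m}$, so no nonzero element of $A$ vanishes on a component.
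Hence $R$ embeds in $R\otimes_AF$, which is a reduced $F$-algebra of dimension $d$.
It is therefore a product of finite separable field extensions of $F$.
It follows that there are exactly $d$ homomorphisms of $A$-algebras $\varphi_1,\ldots,\varphi_d:R\to\bar F$, and that their kernels have zero intersection.
Put $s_j=\varphi_j(x)$ and $B=A[s_1,\ldots,s_d]\subset\bar F$.
Then $B$ is a domain, it is finite over $A$, and property 2 holds.

To grade $B$, let $X_1,\ldots,X_d$ be $m$-tuples of variables of degree one, and let $\mathfrak p$ be the kernel of the map $A[X_1,\ldots,X_d]\to B$ that sends $X_j$ to $s_j$.
This prime contains the homogeneous ideal $\mathfrak a$ generated by all $f(X_j,y)$ with $f\in I(V)$.
The quotient by $\mathfrak a$ is finite over $A$, so its dimension is at most $n-m=\dim B$.
Thus $\mathfrak p$ is minimal over $\mathfrak a$, and it is homogeneous by (F2).
So $B$ is graded, with the entries of the $s_j$ in degree one.

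Let $\Omega$ be the fraction field of $B$.
Every $F$-automorphism of $\bar F$ permutes the $\varphi_j$, so $\Omega$ is Galois over $F$.
Its Galois group $\mathcal G$ permutes the $s_j$ and hence acts on $B$ by graded automorphisms.
The trace of an element of $B$ lies in $F$ and is integral over $A$.
It lies in $A$ because $A$ is integrally closed.
Since $B$ spans $\Omega$ over $F$, we can choose an $F$-basis $b_1,\ldots,b_G$ of $\Omega$ consisting of homogeneous elements of $B$.
The trace form of a separable extension is nondegenerate, which proves property 1.

We prove property 3 by induction on $T$.
The case $T=1$ is property 2.
Let $T\ge2$, and let $f$ satisfy the hypothesis.
Then $f\in I(V)$, and each $\partial f/\partial x_i$ satisfies the hypothesis with $T-1$ in place of $T$.
The derivation $\partial/\partial y_l$ of $F$ extends to a derivation $\delta_l$ of $\Omega$.
For $|\alpha|<T-1$, applying $\delta_l$ to the identity $\partial_x^\alpha f(s_j,y)=0$ gives
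\[
0=\partial_x^\alpha\partial_{y_l}f(s_j,y)+\sum_{i=1}^m\partial_{x_i}\partial_x^\alpha f(s_j,y)\,\delta_l(s_{ji})
=\partial_x^\alpha\partial_{y_l}f(s_j,y).
\]
So each $\partial f/\partial y_l$ also satisfies the hypothesis with $T-1$.
By induction all first derivatives of $f$ lie in $I_{T-1}(V)$, and hence $f\in I_T(V)$.
\end{proof}

Let $\St=B[x]$ and $e_i=\deg b_i$.
For an $m$-tuple $u$, let $(u)^T$ denote the $T$th power of the ideal generated by its entries.
By Taylor's formula, $f\in(x-s)^T$ if and only if $\partial_x^\alpha f$ vanishes at $x=s$ for all $|\alpha|<T$.
Define
\[
K=\bigcap_{j=1}^d(x-s_j)^T\subset\St .
\]

\begin{lemma}\label{lem:descent}
For every homogeneous ideal $J\subset S$ and every $k$,
\[
\dim(J\St)_k\ge\sum_{i=1}^G\dim J_{k-e_i},
\qquad
\dim(J\St\cap K)_k\le\sum_{i=1}^G\dim\{J\cap I_T(V)\}_{k+e_i}.
\]
\end{lemma}

\begin{proof}
The $b_i$ are linearly independent over $A$, and hence over $S=A[x]$.
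So $J\St$ contains the direct sum of the $b_iJ$, which gives the first inequality.

Let $\mathcal G$ act on $\St$ through the coefficients.
Then $\Tr:\St\to S$ is $S$-linear and preserves degree, so $\Tr(J\St)\subset J$.
The ideal $K$ is stable under $\mathcal G$, because $\mathcal G$ permutes the $s_j$.
Thus $\Tr(K)\subset K\cap S\subset I_T(V)$, by property 3 of Lemma \ref{lem:branch}.
It follows that
\[
f\mapsto\big(\Tr(b_1f),\ldots,\Tr(b_Gf)\big)
\]
maps $(J\St\cap K)_k$ into $\bigoplus_i\{J\cap I_T(V)\}_{k+e_i}$.
This map is injective by property 1, applied to each coefficient of $f$.
\end{proof}

\subsection{Moving the branches apart}

\begin{lemma}\label{lem:semi}
Let $B'\supset B$ be a graded algebra, let $w_1,\ldots,w_d\in(B'_1)^m$, and let $N\subset B'[x]$ be a graded subspace.
For $\varepsilon\in\C$ put
\[
K(\varepsilon)=N\cap\bigcap_{j=1}^d(x-s_j-\varepsilon w_j)^T .
\]
For each $k$ and $T$, we have $\dim K(0)_k\ge\dim K(\varepsilon)_k$ for all but finitely many $\varepsilon$.
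\end{lemma}

\begin{proof}
The space $K(\varepsilon)_k$ is the kernel of the linear map
\[
N_k\to\bigoplus_{j=1}^d\ \bigoplus_{|\alpha|<T}B'_{k-|\alpha|},
\qquad
f\mapsto\big(\partial_x^\alpha f\,|_{x=s_j+\varepsilon w_j}\big)_{j,\alpha}.
\]
The two spaces are finite dimensional and do not depend on $\varepsilon$.
The entries of the matrix of this map are polynomials in $\varepsilon$.
Its rank therefore takes its largest value at all but finitely many $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
For the first property, let $w_1,\ldots,w_d$ be $m$-tuples of new variables of degree one.
Apply Lemma \ref{lem:semi} with $B'=B[w]$ and $N=J\St[w]$.
At $\varepsilon=0$ we have $K(0)=(J\St\cap K)[w]$, so
\[
H_{K(0)}(\xi)=(1-\xi)^{-dm}H_{J\St\cap K}(\xi).
\]
For $\varepsilon\ne0$, put $u_j=x-s_j-\varepsilon w_j$.
Then $\St[w]=\St[u]$ is a polynomial ring over $\St$ in the $dm$ variables $u$, and $N=\bigoplus_\beta J\St\,u^\beta$.
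Hence $K(\varepsilon)$ is the direct sum of the spaces $J\St\,u^\beta$ over those monomials $u^\beta$ that have degree at least $T$ in every $u_j$.
Its dimensions are the same for all $\varepsilon\ne0$, and
\[
H_{K(\varepsilon)}(\xi)=(1-\xi)^{-dm}q_{m,T}(\xi)^dH_{J\St}(\xi).
\]
Lemma \ref{lem:semi} applies in each degree and gives $H_{J\St\cap K}\ge q_{m,T}^d\,H_{J\St}$.
Combining this with Lemma \ref{lem:descent},
\[
\Big(\sum_i\xi^{-e_i}\Big)H_{J\cap I_T(V)}(\xi)
\ \ge\ H_{J\St\cap K}(\xi)
\ \ge\ q_{m,T}(\xi)^d\Big(\sum_i\xi^{e_i}\Big)H_J(\xi).
\]
The first property follows with $\kappa(\xi)=\sum_i\xi^{e_i}/\sum_i\xi^{-e_i}$.

For the second property we take the $w_j$ from among the existing variables.
Since $dm\le n$, we can write $y=(w_2,\ldots,w_d,y')$, where each $w_j$ has $m$ entries and $y'$ has $n-dm$.
Put $w_1=0$ and $u_j=x-s_j-\varepsilon w_j$.

We claim that, for large $|\varepsilon|$, the $n$ elements $u_1,\ldots,u_d,y'$ have no common zero on the variety of $\St$ other than the origin.
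By (F1) and compactness, there is a constant $c_0$ such that $|x|\le c_0|y|$ on $V$.
A point of the variety of $\St$ is a tuple $(x,y,s_1,\ldots,s_d)$, and it satisfies $(s_j,y)\in V$ by property 2 of Lemma \ref{lem:branch}.
At a common zero we have $x=s_1$, $y'=0$, and $\varepsilon w_j=s_1-s_j$ for $j\ge2$.
Thus $|\varepsilon||y|\le2c_0\sqrt d\,|y|$.
If $|\varepsilon|>2c_0\sqrt d$, this forces $y=0$, and then $s_j=0$ and $x=0$.

Apply Lemma \ref{lem:semi} with $B'=B$ and $N=\St$, so that $K(0)=K$.
The exceptional values of $\varepsilon$, over all $k$ and $T$, form a countable set.
Fix one $\varepsilon$ outside this set with $|\varepsilon|>2c_0\sqrt d$.
By (F3), $\St$ is finite over the polynomial ring $A'=\C[u_1,\ldots,u_d,y']$.
By (F4), its rank over $A'$ equals its rank over $S$, which is $G$.
Choose $G$ homogeneous elements $b_i'\in\St$ that are linearly independent over $A'$, and let $e'$ be their largest degree.

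The ideal $K(\varepsilon)$ contains the product of each $b'_i$ with each monomial of $A'$ that has degree at least $T$ in every $u_j$.
These products are linearly independent over $\C$.
Both $M(k,T)$ and $\dim I_T(V)_k$ are nondecreasing in $k$, because multiplication by a variable is injective.
With $e=\max_ie_i$, Lemma \ref{lem:descent} for $J=S$ now gives
\[
G\dim I_T(V)_{k+e'+e}\ \ge\ \dim K_{k+e'}\ \ge\ \dim K(\varepsilon)_{k+e'}\ \ge\ G\,M(k,T).
\]
Neither $e$ nor $e'$ depends on $k$ or $T$, so we may take $c=e+e'$.
\end{proof}

\subsection{From dimensions to probabilities}

For $\nu>0$ and an entire function $f=\sum_\alpha c_\alpha z^\alpha$, define
\begin{equation}\label{eq:fock}
\|f\|_\nu^2=\Big(\frac\nu\pi\Big)^n\int_{\C^n}|f(z)|^2e^{-\nu|z|^2}\,dz=\sum_\alpha|c_\alpha|^2\frac{\alpha!}{\nu^{|\alpha|}} .
\end{equation}
Let $\psi_T(\lambda)=e^{-\lambda}\sum_{l\ge T}\lambda^l/l!$ be the probability that a Poisson variable with mean $\lambda$ is at least $T$.

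\begin{lemma}\label{lem:pointwise}
Let $f_1,f_2,\ldots\in I_T(V)$ be orthonormal for $\|\cdot\|_\nu$, where $V$ is any variety.
Then, for every $z$,
\[
\sum_l|f_l(z)|^2e^{-\nu|z|^2}\le\psi_T\{\nu\dist(z,V)^2\}.
\]
\end{lemma}

\begin{proof}
Each partial sum $\sum_{l\le L}|f_l(z)|^2$ is the largest value of $|f(z)|^2$ over unit vectors $f$ in the span of $f_1,\ldots,f_L$.
So it suffices to prove the bound for a single $f\in I_T(V)$ with $\|f\|_\nu=1$.
Let $v$ be a point of $V$ nearest to $z$, and put
\[
g(\zeta)=f(v+\zeta)\exp\Big(-\nu\sum_j\zeta_j\bar v_j-\frac\nu2|v|^2\Big).
\]
Then $|g(\zeta)|^2e^{-\nu|\zeta|^2}=|f(v+\zeta)|^2e^{-\nu|v+\zeta|^2}$, so $\|g\|_\nu=1$.
The function $g$ is entire, and its Taylor series at zero has no terms of degree less than $T$.
By \eqref{eq:fock} and the Cauchy--Schwarz inequality,
\[
|g(\zeta)|^2\le\sum_{|\alpha|\ge T}\frac{\nu^{|\alpha|}|\zeta^\alpha|^2}{\alpha!}=\sum_{l\ge T}\frac{(\nu|\zeta|^2)^l}{l!}.
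\]
Taking $\zeta=z-v$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gauss}]
Translation and scaling preserve degree and codimension, so we may assume that $\theta=0$ and $\sigma=1$.
Suppose first that all $t_i>0$.
Fix $\nu>0$, and put $\xi=\nu/(\nu+1)$ and $T_i=\lceil\nu t_i\rceil$.

Let $\hat V_i\subset\C^{n+1}$ be the cone over the projective closure of $V_i$.
It has codimension $m_i$ and degree $d_i$.
Let $J=\bigcap_iI_{T_i}(\hat V_i)$.
The polynomial ring in $n+1$ variables has Hilbert series $(1-\xi)^{-n-1}$.
Starting from this ring and applying the first property of Theorem \ref{thm:count} once for each $i$, we obtain
\begin{equation}\label{eq:series}
(1-\xi)^{n+1}H_J(\xi)\ \ge\ \prod_{i=1}^p\kappa_i(\xi)\,q_{m_i,T_i}(\xi)^{d_i}.
\end{equation}

Let $W_k$ be the space of polynomials on $\C^n$ of degree at most $k$ that lie in every $I_{T_i}(V_i)$, and let $W_{-1}=0$.
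Setting the homogenizing variable equal to one embeds $J_k$ in $W_k$.
Apply the Gram--Schmidt process for $\|\cdot\|_\nu$ along $W_0\subset W_1\subset\cdots$.
This gives an orthonormal sequence $f_1,f_2,\ldots$ in which exactly $\dim W_k-\dim W_{k-1}$ members have degree $k$.

If $f$ has degree $k$ and $\|f\|_\nu=1$, then \eqref{eq:fock} gives
\[
\E\,|f(Z)|^2e^{-\nu|Z|^2}=(\nu+1)^{-n}\|f\|_{\nu+1}^2\ \ge\ (1-\xi)^n\xi^k .
\]
Summing over the sequence,
\begin{align*}
\E\sum_l|f_l(Z)|^2e^{-\nu|Z|^2}
&\ge(1-\xi)^n\sum_k\xi^k(\dim W_k-\dim W_{k-1})\\
&=(1-\xi)^{n+1}\sum_k\xi^k\dim W_k\ \ge\ (1-\xi)^{n+1}H_J(\xi).
\end{align*}
Lemma \ref{lem:pointwise} applies to this sequence for each $i$.
Together with \eqref{eq:series}, it yields
\begin{equation}\label{eq:finite}
\E\min_{i\le p}\psi_{T_i}(\nu D_{V_i})\ \ge\ \prod_{i=1}^p\kappa_i(\xi)\,q_{m_i,T_i}(\xi)^{d_i}.
\end{equation}

Now let $\nu\to\infty$.
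On the left, $\psi_{T_i}\le1$, and $\psi_{T_i}(\nu D_{V_i})\to0$ on the event $D_{V_i}<t_i$ by Markov's or Chebyshev's inequality applied to the centered Poisson variable.
By dominated convergence, the limit superior of the left side is at most $\P(D_{V_i}\ge t_i\text{ for all }i)$.

On the right, $\kappa_i(\xi)\to1$.
Moreover, $q_{m,T}(\xi)=\P(N_1+\cdots+N_m\ge T)$, where the $N_j$ are independent with $\P(N_j\ge l)=\xi^l$ for integers $l\ge0$.
Each $N_j/\nu$ converges in law to a standard exponential variable, so $q_{m_i,T_i}(\xi)\to Q_{m_i}(t_i)$.
Thus
\[
\P(D_{V_i}\ge t_i\text{ for all }i)\ge\prod_iQ_{m_i}(t_i)^{d_i}.
\]
For arbitrary $t_i\ge0$, apply this with $t_i+\eta$ and let $\eta\downarrow0$ to obtain \eqref{eq:main}.
The case of equality follows from the independence of disjoint blocks of $Z$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:weibull}]
We have
\[
-\frac{Q_m'(t)}{Q_m(t)}=\frac{t^{m-1}/(m-1)!}{\sum_{j<m}t^j/j!}\le\frac{t^{m-1}}{(m-1)!},
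\]
so $Q_m(t)\ge\exp(-t^m/m!)$.
The first inequality now follows from Theorem \ref{thm:gauss}, and the second follows by integrating over $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
Let $h_k=\dim S_k=\binom{k+n-1}{n-1}$, and give $S_k$ the unitarily invariant norm $\|f\|^2=\E|f(U)|^2$.
The monomials are orthogonal, and $\|z^\alpha\|^2=\alpha!/(h_k\,k!)$.

Let $f\in I_T(V)_k$ have norm one, and let $z$ be a unit vector.
Since $m<n$, the cone $V$ is a union of complex lines, and one of them realizes $\dist(z,V)$.
After a unitary change of coordinates this line is the first axis, so that $\dist(z,V)^2=1-|z_1|^2$.
The polynomial $f$ is homogeneous and vanishes to order $T$ at $(1,0,\ldots,0)$.
Hence each of its monomials has degree at least $T$ in $z_2,\ldots,z_n$.
By the Cauchy--Schwarz inequality and the multinomial theorem,
\[
|f(z)|^2\le h_k\sum_{|\alpha|=k,\ k-\alpha_1\ge T}\frac{k!}{\alpha!}|z^\alpha|^2=h_k\,\phi_{k,T}\{\dist(z,V)^2\},
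\]
where $\phi_{k,T}(\lambda)$ is the probability that a binomial variable with parameters $k$ and $\lambda$ is at least $T$.

As in Lemma \ref{lem:pointwise}, the same bound holds for $\sum_l|f_l(z)|^2$, where the $f_l$ form an orthonormal basis of $I_T(V)_k$.
Taking expectations at $z=U$ and using the second property of Theorem \ref{thm:count}, for $k\ge c$,
\[
\E\,\phi_{k,T}\{\dist(U,V)^2\}\ \ge\ \frac{\dim I_T(V)_k}{h_k}\ \ge\ \frac{M(k-c,T)}{h_k}.
\]

Fix $s>0$, put $T=\lceil ks\rceil$, and let $k\to\infty$.
By the law of large numbers and dominated convergence, the limit superior of the left side is at most $\P\{\dist(U,V)^2\ge s\}$.
For the right side, $h_{k-c}/h_k\to1$.
The exponent vector of a uniformly chosen monomial of degree $k-c$, divided by $k$, converges in law to the uniform distribution on the simplex.
This is the distribution of $(|U_1|^2,\ldots,|U_n|^2)$.
Each $|U^{(j)}|^2$ has a continuous distribution because $m<n$, so the right side tends to $\P(\min_j|U^{(j)}|^2>s)$.
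Replacing $s$ by $s+\eta$ and letting $\eta\downarrow0$ gives the theorem for all $s\ge0$.
\end{proof}

\end{document}
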